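\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{theoremu}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{claimu}{Claim}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\pib}{\overline{\pi}}
\newcommand{\rhob}{\overline{\rho}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
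\DeclareMathOperator{\Sw}{Sw}

\title{An Abhyankar theorem for algebraic monodromy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article we determine which linear algebraic groups are monodromy groups of arithmetic $\ell$-adic local systems on a given affine curve over $\overline{\F}_p$. We also show that every connected semisimple group occurs on the affine line over $\F_p$ itself, and on every projective curve of genus at least two over $\overline{\F}_p$. The method is to enlarge a given monodromy group by a chain of congruences at large primes. Over a fixed finite field, the congruences are found by applying Chebotarev's theorem to a Fourier transform. As an application, we obtain \'etale covers of $\A^1_{\F_p}$ whose Galois groups are finite groups of any prescribed split Lie type.
\end{abstract}

\maketitle

\tableofcontents

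\section*{Introduction}

A recurring theme in the Galois theory of curves in characteristic $p$ is that wild ramification makes almost anything possible. The model statement is Abhyankar's conjecture \cite{Abh57}, proved by Raynaud \cite{Ray94} and Harbater \cite{Har94}. Let $X$ be the complement of $s\geq 1$ points in a smooth projective curve of genus $g$ over $k=\overline{\F}_p$. For a finite group $H$, write $p(H)$ for the subgroup generated by the elements of $p$-power order. Then $H$ is a quotient of $\pi_1(X)$ if and only if $H/p(H)$ can be generated by $2g+s-1$ elements.

The local systems that come from exponential sums, or from families of varieties, usually have infinite monodromy, and one would like to know which \emph{algebraic} groups arise from them. Fix a prime $\ell\neq p$, and call a lisse $\Qb_\ell$-sheaf on $X$ \emph{arithmetic} if its semisimplification descends to a model of $X$ over a finite field. All sheaves of geometric origin have this property. The monodromy group of such a sheaf, meaning the Zariski closure of the image of $\pi_1(X)$, is subject to a constraint which is invisible for finite groups: by a theorem of Grothendieck, its radical is unipotent \cite[1.3.8]{Del80}.

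Many groups have been realised by explicit constructions. Katz obtained classical groups and $G_2$ from exponential sums \cite{Kat88,Kat90}. Heinloth, Ng\^o and Yun obtained $G_2$, $F_4$, $E_7$ and $E_8$ on $\mathbb{G}_m$ \cite{HNY13}, and there are tame examples on the thrice punctured line due to Yun \cite{Yun14}. On the affine line there are the Airy sheaves of Jakob, Kamgarpour and Yi \cite{JKY21}, whose monodromy has recently been studied by Xu and Yi \cite{XY26}. In each case the curve is special, and the group obtained depends on the Dynkin type and on $p$. A different source of examples is the lifting theorem of B\"ockle, Harris, Khare and Thorne \cite[\S5]{BHKT19}, who point out that it yields many Zariski dense representations into any connected semisimple group.

Our first result is a complete answer for affine curves over $k$. For a linear algebraic group $G$, let $p(G)$ be the Zariski closure of the subgroup generated by the elements of $p$-power order.

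\begin{theoremu}[\ref{theo: main1}]
A linear algebraic group $G$ over $\Qb_\ell$ is the monodromy group of an arithmetic lisse sheaf on $X$ if and only if the radical of $G^\circ$ is unipotent and $G/p(G)$ has a Zariski dense subgroup generated by $2g+s-1$ elements.
\end{theoremu}

This may be compared with Ramis' theorem on differential Galois groups over Riemann surfaces, for which see \cite[Ch.~11]{vdPS03}. The special case where $G$ is connected and semisimple could also be obtained by combining \cite{Ray94} with \cite{BHKT19}. That route gives no control over the field of definition, and Raynaud's theorem is not available on projective curves. The field of definition is a real issue even for finite groups: Abhyankar's affine arithmetical conjecture \cite[Conjecture 5.2]{HOPS18} predicts, among other things, that every finite group with $H=p(H)$ is a quotient of $\pi_1(\A^1_{\F_p})$. Our second result establishes the counterpart of this prediction for connected semisimple groups, and deals with projective curves as well.

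\begin{theoremu}[\ref{theo: main2}, \ref{theo: main3}]
Let $G$ be a connected semisimple group over $\Qb_\ell$.
\begin{enumerate}
\item There is a continuous homomorphism $\pi_1(\A^1_{\F_p})\rightarrow G(\Qb_\ell)$ under which $\pi_1(\A^1_k)$ has Zariski dense image.
\item Every smooth projective curve of genus at least two over $k$ carries an arithmetic lisse sheaf with monodromy group $G$.
\end{enumerate}
\end{theoremu}

There is no condition on $p$, so for instance $E_8$ occurs on the affine line over $\F_2$. More generally, we treat groups $G=G^\circ\rtimes H$ in which the finite group $H$ preserves a pinning of $G^\circ$, a class containing all groups with adjoint identity component. In both settings, such a group occurs if and only if $H$ does. We leave open the remaining disconnected groups in these two settings.

Let us describe the proof for semisimple $G$. There is a representation $V$ of $G$ in which every proper reductive subgroup meeting all components of $G$ has a non-zero invariant. We start from a local system $\rho$ with rather small monodromy, and try to lower the dimension of its geometric invariants in $V$. To do this we pass to a companion of $\rho$ at a large prime, and consider the deformation ring $R$ of its reduction. By de Jong's conjecture, proved by Gaitsgory, $R$ is finite and flat, and by the theory of weights it is reduced. It follows that if a single first order deformation loses an invariant, then so does some lift to characteristic $0$. We then change the prime and start again. The analysis of $R$ follows \cite{dJ01} and \cite{BHKT19}, and the idea of alternating between lifting and changing the prime is that of Khare and Wintenberger \cite{KW09}.

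What is needed at each step, then, is a suitable Frobenius invariant class in the first cohomology of the adjoint representation. Over $k$ one simply enlarges the finite field until all classes become invariant. Over a fixed field $\F_q$ we instead look at the Fourier transform of the adjoint sheaf, and choose a closed point, of degree $e$ say, at which Frobenius acts trivially on it. After pulling back along $x\mapsto x^{q^e}-x$, this point contributes the required class, and we are still on the affine line over $\F_q$. Such points play the role of Ramakrishna's auxiliary primes \cite{Ram02}, but as they lie on the dual line they introduce no new ramified places.

We set up the induction in \S\S\ref{sec: ell}--\ref{sec: def}, and carry it out on the affine line in \S\ref{sec: line} and over $k$ in \S\ref{sec: curves}. The unipotent radical is dealt with in \S\ref{sec: unip}. Some consequences for finite groups of Lie type and for overconvergent $F$-isocrystals are collected in \S\ref{sec: app}.

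\subsection*{Notations and conventions}

\begin{itemize}
\item We fix a prime $p$ and put $k=\overline{\F}_p$. Curves are smooth and geometrically connected. If $X_0$ is a curve over $\F_q\subset k$, we write $X$ for its base change to $k$, and put $\pi=\pi_1(X_0)$ and $\pib=\pi_1(X)$. All homomorphisms from these groups are continuous, and we identify their representations with lisse sheaves.
\item The letters $\lambda,\mu$ denote finite places of $\Qb$ not dividing $p$. The field $\Qb_\lambda$ is the union of the completions at $\lambda$ of all number fields. A \emph{coefficient ring} is the ring of integers of a sufficiently large such completion.
\item Semisimple and reductive groups need not be connected. Semisimple groups over $\Qb_\lambda$ descend to $\Qb$, and up to conjugation so do homomorphisms between them \cite[\S\S2.2--2.3]{Dri18}.
\item For $\rho:\pi\rightarrow G(\Qb_\lambda)$, the Zariski closures of $\rho(\pi)$ and $\rho(\pib)$ are the arithmetic and geometric monodromy groups. If the latter is $G$, we call $\rho$ \emph{geometrically dense}.
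\item For a lisse sheaf $N$, with coefficients in $\Qb_\lambda$ or in a finite field of characteristic different from $p$, we have $H^1(\pib,N)=H^1(X,N)$ and $H^2(\pib,N)\subset H^2(X,N)$. Its Euler characteristic, with or without supports, is given by the Grothendieck--Ogg--Shafarevich formula
\[ \chi(X,N)=\chi(X)\dim N-\sum_{y\notin X}\Sw_y(N). \]
It is unchanged on replacing a $\Qb_\lambda$-sheaf by the reduction of a lattice.
\end{itemize}

\section{Elliptic representations}\label{sec: ell}

Until the end of \S\ref{sec: curves}, $G$ will be a semisimple group over $\Qb$, with Lie algebra $\g$ and component group $H$. We begin by choosing the representation that will measure how far a subgroup is from being all of $G$.

\begin{lemma}\label{lemma: test}
There is a representation $V$ of $G$ with $V^{\g}=0$ and with the following property. If $M\subset G_{\Qb_\lambda}$ is a reductive subgroup which maps onto $H$, and $V^M=0$, then $M=G$.
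\end{lemma}

\begin{proof}
Let $\fr{a}$ be a minimal non-zero $G$-stable ideal of $\g$. By Jordan's theorem there is a constant $c$ such that every finite subgroup of $\GL(\fr{a})$ has an abelian subgroup of index at most $c$. The irreducible representations of such a finite group have dimension at most $c$. The image of $G$ in $\GL(\fr{a})$ is semisimple of positive dimension, so it has an irreducible representation $W_{\fr{a}}$ of dimension greater than $c$. Put $W=\g\oplus\bigoplus_{\fr{a}}W_{\fr{a}}$, and let $V$ be the $G$-stable complement of $\End(W)^{G^\circ}$ in $\End(W)$.

If $M$ is as in the statement, then $\End(W)^M=\End(W)^G$. As $M$ is reductive, every $M$-stable subspace of $W$ is the image of an $M$-equivariant idempotent, and is therefore $G$-stable. In particular $M$ acts irreducibly on each $W_{\fr{a}}$, and $\mathrm{Lie}(M)$ is a sum of some of the ideals $\fr{a}$. If one ideal $\fr{a}$ were missing, then $M^\circ$ would act trivially on it. The image of $M$ in $\GL(\fr{a})$ would then be finite, and could not act irreducibly on $W_{\fr{a}}$. Hence $M\supset G^\circ$, and so $M=G$.
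\end{proof}

We fix such a $V$, and spread everything out over the ring of $S$-integers of a number field. For $S$ big enough, we obtain a smooth closed subgroup scheme $\ca{G}\subset\GL_r$ such that $\ca{G}^\circ$ is split semisimple, $\ca{G}/\ca{G}^\circ$ is the constant group $H$, and every component has a section. We may also assume that $V$ extends to a representation of $\ca{G}$ which has no $\g$-invariants in any fibre.

A prime $\ell$, or a place above it, will be called \emph{large} if $\ell$ is prime to $S$ and to $p|H|$, if $\ell\geq r+\dim\g+3$, and if $\ell$ does not divide any of the characters
\[ \delta_P=\text{the sum of the roots in the unipotent radical of }P. \]
Here $P$ runs over the proper standard parabolic subgroups of $G^\circ$, and divisibility refers to the character lattice of a maximal torus. All but finitely many primes are large.

\begin{lemma}\label{lemma: BT}
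Let $\Omega$ be an algebraically closed field over our ring of $S$-integers, whose characteristic is zero or large. Suppose that a subgroup $\Delta\subset\ca{G}(\Omega)$ normalises a non-trivial closed unipotent subgroup of $\ca{G}^\circ_\Omega$. Then the $\Delta$-module $\g_\Omega$ has a trivial composition factor.
\end{lemma}

\begin{proof}
By Borel--Tits \cite[Proposition 3.1]{BT71}, there is a proper parabolic subgroup $P\subset\ca{G}^\circ_\Omega$ preserved by all automorphisms which preserve the given unipotent subgroup. So $\Delta$ normalises $P$. Let $\fr{n}$ be the Lie algebra of the unipotent radical of $P$. The linear form $Y\mapsto\mathrm{tr}(\mathrm{ad}\,Y\mid\fr{n})$ on $\mathrm{Lie}(P)$ is $\Delta$-invariant. It is non-zero, since on the Lie algebra of a maximal torus it is the differential of $\delta_P$.
\end{proof}

\begin{definition}
Let $\Omega$ be either $\Qb_\lambda$ or the residue field of a coefficient ring at a large place. A homomorphism $\rho:\pi\rightarrow\ca{G}(\Omega)$ is \emph{elliptic} if $\pib$ maps onto $H$, and the $\pib$-module $\g_\Omega$ has no trivial composition factor. Its \emph{defect} is
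\[ d(\rho)=\dim V_\Omega^{\pib}. \]
\end{definition}

By the Brauer--Nesbitt theorem, any lift to characteristic $0$ of an elliptic homomorphism is elliptic.

\begin{lemma}\label{lemma: ell}
Let $\rho:\pi\rightarrow G(\Qb_\lambda)$ be elliptic. Then its geometric monodromy group $M$ is semisimple, and has finite index in its arithmetic monodromy group $L$. If $d(\rho)=0$, then $\rho$ is geometrically dense.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma: BT}, the unipotent radical of $M$ is trivial. As the radical of $M^\circ$ is unipotent \cite[1.3.8]{Del80}, $M$ is semisimple. Since $L$ normalises $M$, we have
\[ \mathrm{Lie}(L)/\mathrm{Lie}(M)\subset(\g/\mathrm{Lie}(M))^M=0. \]
The last assertion follows from Lemma \ref{lemma: test}.
\end{proof}

Our supply of elliptic homomorphisms will come from $\SL_2$. Fix a pinning of $G^\circ$, and let $E\subset G$ be its stabiliser. This is a finite group, an extension of $H$ by the centre of $G^\circ$. The pinning determines a principal homomorphism $\varphi:\SL_2\rightarrow G^\circ$, whose image commutes with $E$ and has no invariants in $\g$ \cite{Kos59}. Write $S^j$ for the $j$th symmetric power of the standard representation of $\SL_2$.

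\begin{lemma}\label{lemma: seed}
Let $\sigma:\pi\rightarrow\SL_2(\Qb_\lambda)$ be geometrically dense, and let $\tau:\pi\rightarrow E$ be such that $\pib$ maps onto $H$. Then $\rho=(\varphi\circ\sigma)\cdot\tau$ is elliptic. For any representation $W$ of $G$, the composition factors of $W$ under $\pib$ are its irreducible constituents $S^j\otimes B$ under $\SL_2\times\tau(\pib)$. If $W=\g$, then all of them have $j>0$. If $G^\circ$ acts non-trivially on $W$, then at least one has $j>0$.
\end{lemma}

\begin{proof}
Since $\SL_2$ is connected, $\sigma(\pib\cap\ker\tau)$ is dense in it. So the geometric monodromy group of $(\sigma,\tau)$ is $\SL_2\times\tau(\pib)$, and everything but the last sentence follows. For that, suppose that $\SL_2$ acts trivially on $W$. The kernel of $\g\rightarrow\End(W)$ is then an ideal containing $d\varphi(\fr{sl}_2)$. The complementary ideal is centralised by $\varphi$, and is therefore zero.
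\end{proof}

\begin{definition}
We say that $G$ is \emph{pinned} if $E\rightarrow H$ has a section.
\end{definition}

This holds whenever $G$ is connected, and whenever $G^\circ$ is adjoint.

\section{Companions and reduction at large places}\label{sec: comp}

We will use two consequences of L.~Lafforgue's work \cite{Laf02}, both due to Drinfeld.

\begin{theorem}[\cite{Dri18}, Theorem 1.4.1]\label{theo: comp}
Let $L$ be a semisimple group over $\Qb$, and suppose that $\rho_\lambda:\pi\rightarrow L(\Qb_\lambda)$ has Zariski dense image. Then for every $\mu$ there is a homomorphism $\rho_\mu:\pi\rightarrow L(\Qb_\mu)$ with Zariski dense image, which induces the same map $\pi\rightarrow\pi_0(L)$ as $\rho_\lambda$. In every representation of $L$, the characteristic polynomials of Frobenius elements under $\rho_\lambda$ and $\rho_\mu$ lie in $\Qb[T]$ and are equal.
\end{theorem}

\begin{theorem}[\cite{Dri18}, Appendix E; \cite{BGP19}, \S6]\label{theo: irred}
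An absolutely irreducible compatible system of representations of $\pi$, with coefficients in a number field, has absolutely irreducible reduction at all but finitely many places.
\end{theorem}

We call the $\rho_\mu$ \emph{companions} of $\rho_\lambda$. The geometric monodromy group $M$ of $\rho_\mu$ is normal in $L$ with commutative quotient, so it contains $L^\circ$. It is thus determined by the map $\pi\rightarrow\pi_0(L)$, and does not depend on $\mu$. For any representation $J$ of $M$, the number $\chi(X,J\circ\rho_\mu)$ is also independent of $\mu$. Indeed, after extending $\F_q$ we have $L=M$, and then it is minus the degree of an $L$-function.

By Lemma \ref{lemma: ell}, this applies to any elliptic $\rho$, after conjugating so that its arithmetic monodromy group is defined over $\Qb$. The companions of $\rho$ are elliptic, with the same defect.

\begin{lemma}\label{lemma: integral}
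If $\mu$ is large, then any $\rho:\pi\rightarrow G(\Qb_\mu)$ is $G^\circ$-conjugate to a homomorphism with values in $\ca{G}(\ca{O})$, for some coefficient ring $\ca{O}$.
\end{lemma}

\begin{proof}
We follow the usual argument for connected groups, as in \cite[\S2]{Lar95}. The image of $\rho$ lies in $G(K)$ for some local field $K\subset\Qb_\mu$. It is compact, so it fixes a point of the building of $G^\circ$ over $K$, and hence the barycentre of a facet. After conjugating by $G^\circ(K)$, this barycentre lies in the standard apartment, and differs from the hyperspecial vertex $v$ defined by $\ca{G}^\circ$ by a rational cocharacter. After a ramified extension of $K$, it is therefore moved to $v$ by an element of the maximal torus. The stabiliser of $v$ in $G^\circ(K)$ is $\ca{G}^\circ(\ca{O}_K)$. Since $\ca{G}(\ca{O}_K)$ fixes $v$ and meets every component, it is the full stabiliser of $v$ in $G(K)$.
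\end{proof}

\begin{proposition}\label{prop: reduce}
Let $\rho:\pi\rightarrow G(\Qb_\lambda)$ be elliptic. Then there is a coefficient ring at a large place, whose residue field $F$ contains the $p$th roots of unity, and an elliptic $\rhob:\pi\rightarrow\ca{G}(F)$, such that:
\begin{enumerate}
\item the $\pib$-modules $\g_F$ and $V_F$ are semisimple, and $d(\rhob)=d(\rho)$;
\item the $\pib$-composition factors of $\g_F$ have the same Euler characteristics as those of $\g\circ\rho$;
\item for any lift $\rho'$ of $\rhob$ to a coefficient ring, and any representation $W$ of $G$, we have $\chi(X,W\circ\rho')=\chi(X,W\circ\rho)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $M$ be the geometric monodromy group of $\rho$, and $\rho_\mu$ its companions.

\begin{claimu}
Let $J$ be a non-trivial irreducible representation of $M$. For $\mu$ above all but finitely many primes, the reduction of $J\circ\rho_\mu$ is absolutely irreducible and non-trivial as a $\pib$-module.
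\end{claimu}

To prove the claim we may extend $\F_q$, and so assume that $\pi$ has dense image in $M$. Let $\pi'\subset\pi$ correspond to the further extension of degree $(\dim J)!$. It also has dense image in $M$. By Theorem \ref{theo: irred}, we may assume that the reduction $\overline{J}$, taken over an algebraically closed field, is irreducible under $\pi'$. By Clifford's theorem it is semisimple under $\pib$. The group $\pi/\pib$ permutes the isotypic components, of which there are at most $\dim J$. So $\pi'$ preserves each of them, and there is only one. Its multiplicity space is an irreducible projective representation of the procyclic group $\pi'/\pib$, and therefore has dimension one. Thus $\overline{J}$ is irreducible under $\pib$. It could only be trivial if $\dim J=1$. In that case $J$ is a non-trivial character of finite order, and it stays non-trivial modulo any place prime to that order. This proves the claim.

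Now let $J_0,\ldots,J_t$ be the distinct irreducible constituents of $\Qb\oplus\g\oplus V$ under $M$. Apply the claim to the non-trivial $J_i$, and to the constituents of $\Hom(J_i,J_j)$ for $i\neq j$. We find a large $\mu$ at which the $J_i$ have absolutely irreducible and pairwise non-isomorphic reductions. By Lemma \ref{lemma: integral} we may assume that $\rho_\mu$ takes values in $\ca{G}(\ca{O})$. Enlarge $\ca{O}$ so that it contains the $p$th roots of unity and each $J_i$ has a $\pib$-stable $\ca{O}$-lattice $\Lambda_i$, and let $\rhob$ be the reduction of $\rho_\mu$.

By Burnside's theorem and Nakayama's lemma, the map $\ca{O}[\pib]\rightarrow\prod_i\End(\Lambda_i)$ is surjective. So $\g_{\ca{O}}$ and $V_{\ca{O}}$ are modules over this product, and are direct sums of copies of the $\Lambda_i$. This shows that $\rhob$ is elliptic, and gives (1) and (2). For (3), choose a $\ca{G}$-stable lattice in $W$ over a larger coefficient ring. Then $W\circ\rho'$ and $W\circ\rho_\mu$ have the same reduction.
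\end{proof}

\section{Deformation rings and lowering the defect}\label{sec: def}

In this section $\ca{O}$ is a coefficient ring at a large place $\mu$, with uniformiser $\varpi$ and residue field $F$ of characteristic $\ell$. We fix an elliptic homomorphism $\rhob:\pi\rightarrow\ca{G}(F)$.

A deformation of $\rhob$ to a complete Noetherian local $\ca{O}$-algebra $A$ with residue field $F$ is a lift $\pi\rightarrow\ca{G}(A)$, taken up to conjugation by the kernel of $\ca{G}(A)\rightarrow\ca{G}(F)$. Put $h^i=\dim H^i(\pi,\g_F)$. Since $h^0=0$, the standard theory \cite{Maz89}, \cite[\S5]{BHKT19} provides a universal deformation ring $R$. Its formation commutes with enlarging $\ca{O}$, its tangent space is $H^1(\pi,\g_F)$, and it is a quotient of $\ca{O}[[x_1,\ldots,x_{h^1}]]$ by an ideal with at most $h^2$ generators. These facts use only the smoothness of $\ca{G}$, and not its connectedness.

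The essential input is the following, which was conjectured in \cite{dJ01}.

\begin{theorem}[Gaitsgory, \cite{Gai07}]\label{theo: dJ}
Let $F$ be a finite field of characteristic different from $2$ and $p$. Under any homomorphism $\pi\rightarrow\GL_r(F((t)))$, the image of $\pib$ is finite.
\end{theorem}

For connected groups the next result is in \cite[\S5]{BHKT19}. We give a proof which covers the disconnected case.

\begin{proposition}\label{prop: ring}
The ring $R$ is finite and flat over $\ca{O}$, and reduced.
\end{proposition}

\begin{proof}
By ellipticity $H^0(\pib,\g_F)=0$. We also have $H^2(\pib,\g_F)=0$, either because $X$ is affine, or by Poincar\'e duality and ellipticity. Thus $H^1(\pi,\g_F)$ and $H^2(\pi,\g_F)$ are the invariants and coinvariants of Frobenius on $H^1(\pib,\g_F)$, and $h^1=h^2$. It follows that if $R/\varpi$ is Artinian, then $\varpi$ and the relations form a regular sequence, and $R$ is finite and flat.

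Suppose that $R/\varpi$ is not Artinian. Normalising a one-dimensional integral quotient, and enlarging $\ca{O}$, we get a map $x:R\rightarrow F[[t]]$ whose image generates the field $K=F((t))$. In particular the derivation $x'=\frac{d}{dt}\circ x$ is non-zero. Let $\rho_x:\pi\rightarrow\ca{G}(F[[t]])$ be the corresponding lift. The map $x+\epsilon x':R\rightarrow F[[t]][\epsilon]$, where $\epsilon^2=0$, classifies the lift $(1+\epsilon c)\rho_x$, where
\[ c(\gamma)=\frac{d\rho_x(\gamma)}{dt}\,\rho_x(\gamma)^{-1}\in\g_{F[[t]]}. \]
We will show that the cocycle $c$ is a coboundary. This gives $x'=0$, a contradiction.

By Theorem \ref{theo: dJ} the group $\Delta=\rho_x(\pib)$ is finite, and $c|_{\pib}$ visibly factors through it. By Brauer--Nesbitt, $\g_K$ has no trivial composition factor under $\Delta$. Any normal $\ell$-subgroup of $\Delta$ is unipotent and contained in $\ca{G}^\circ$, so is trivial by Lemma \ref{lemma: BT}. A theorem of Guralnick \cite[Theorem A]{Gur99} says that for a finite group with no non-trivial normal $\ell$-subgroup, every faithful representation in characteristic $\ell$ of dimension at most $\ell-2$ is semisimple. Applying this to the direct sum of $K^r$ and an extension of $K$ by $\g_K$, we find that $H^1(\Delta,\g_K)=0$. So $c|_{\pib}$ is a coboundary over $K$. Since $\g_K^{\pib}=0$, it follows that $c$ itself is the coboundary of some $Y\in\g_K$. If $Y$ had a pole, its leading coefficient would be a non-zero invariant in $\g_F$. Hence $Y\in\g_{F[[t]]}$, as required.

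For reducedness, it is now enough to show that at each point $x:R\rightarrow\Qb_\mu$, every $\ca{O}$-linear derivation $R\rightarrow\Qb_\mu$ vanishes. After scaling, such a derivation defines a cocycle as above, and it is zero if this cocycle is a coboundary over $\Qb_\mu$. So we need $H^1(\pi,\g\circ\rho_x)=0$. Now $\rho_x$ is elliptic, so its arithmetic monodromy group is semisimple by Lemma \ref{lemma: ell}. The irreducible constituents of $\g\circ\rho_x$ therefore have determinants of finite order, and are pure of weight $0$ \cite[Th\'eor\`eme VII.6]{Laf02}. Hence $H^1(X,\g\circ\rho_x)$ has weights at least $1$ \cite[3.3.5]{Del80}, and has no Frobenius invariants. As $H^0(X,\g\circ\rho_x)=0$, we are done.
\end{proof}

The effect of a first order deformation on the invariants in $V$ is governed by the $\pi$-equivariant map
\[ \alpha:\g_F\rightarrow\Hom(V_F^{\pib},V_F),\qquad \alpha(Y)(v)=Yv. \]
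Here is the basic step of our induction.

\begin{proposition}\label{prop: lower}
Suppose that some $c\in H^1(\pi,\g_F)$ has non-zero image under $\alpha$ in $H^1(\pib,\Hom(V_F^{\pib},V_F))$. Then $\rhob$ has a lift $\rho'$ to a coefficient ring with $d(\rho')<d(\rhob)$.
\end{proposition}

\begin{proof}
Put $d=d(\rhob)$, and suppose that $d(\rho_x)\geq d$ for every $\ca{O}$-algebra map $x:R\rightarrow\Qb_\mu$. By Proposition \ref{prop: ring}, an element of $R$ which is killed by all these $x$ is zero.

Let $\pi$ act on $V_R$ through a universal lift. Choose $\gamma_1,\ldots,\gamma_t\in\pib$ whose images generate $\rhob(\pib)$, and consider
\[ \delta=(\gamma_i-1)_i:V_R\rightarrow V_R^{\oplus t}. \]
Modulo the maximal ideal of $R$, this has a kernel of dimension $d$. So in suitable bases
\[ \delta=\begin{pmatrix}1&0\\0&B\end{pmatrix}, \]
where $B$ has $d$ columns. At each $x$ the kernel of $\delta$ has dimension at least $d$, so $x(B)=0$. Hence $B=0$, and $\ker\delta$ is a free direct summand of $V_R$ of rank $d$, which reduces to $V_F^{\pib}$. Its fibre at each $x$ contains the $\pib$-invariants of $\rho_x$, and so equals them for reasons of dimension. Therefore $\pib$ acts trivially on $\ker\delta$.

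Now specialise along the map $R\rightarrow F[\epsilon]$ which classifies $(1+\epsilon c)\rhob$. We find that every $v\in V_F^{\pib}$ lifts to a $\pib$-invariant vector $v+\epsilon w$. This means that $c(\gamma)v=w-\gamma w$ for all $\gamma\in\pib$. Letting $v$ run through a basis, we see that $\alpha\circ c$ is a coboundary on $\pib$, contrary to hypothesis.
\end{proof}

\begin{remark}\label{rem: J}
Suppose that $\rhob$ is given by Proposition \ref{prop: reduce}, and that $d(\rhob)>0$. Then $\alpha\neq0$, because $V_F$ has no $\g_F$-invariants. The source and target of $\alpha$ are semisimple under $\pib$. So there is an irreducible $\pib$-submodule $J\subset\g_F$ which $\alpha$ maps isomorphically onto a direct summand of the target. By ellipticity, $J$ is non-trivial.
\end{remark}

\section{The affine line over a finite field}\label{sec: line}

We now take $X_0=\A^1_{\F_q}$. There is no reason for a class $c$ as in Proposition \ref{prop: lower} to exist, since $H^1(\pi,\g_F)$ may well be zero. The purpose of the next result is to create one.

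\begin{proposition}\label{prop: fourier}
Let $F$ be a finite field of characteristic different from $p$, containing the $p$th roots of unity. Let $\alpha:N\rightarrow N'$ be a morphism of lisse $F$-sheaves on $\A^1_{\F_q}$. Suppose that over $k$ there is a non-trivial irreducible lisse subsheaf $J\subset N$ which $\alpha$ maps isomorphically onto a direct summand of $N'$. Then there is a finite morphism $f:\A^1_{\F_q}\rightarrow\A^1_{\F_q}$ such that:
\begin{enumerate}
\item $f_*:\pib\rightarrow\pib$ is surjective;
\item the map $H^1(\A^1_{\F_q},f^*N)\rightarrow H^1(\A^1_k,f^*N')$ is non-zero.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a non-trivial character $\psi:\F_p\rightarrow F^\times$. For $b\in k$, let $\ca{L}_b$ be the Artin--Schreier sheaf $\ca{L}_{\psi(bx)}$. We write $\Sw$ for the Swan conductor at infinity. If $I$ is a non-trivial irreducible lisse sheaf on $\A^1_k$, then
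\[ \Sw(I)-\dim I=\dim H^1(\A^1_k,I)\geq0. \]
Put $m=p+1\geq3$. Let $N_1$, $N_1'$ and $J_1$ be the pull-backs of $N$, $N'$ and $J$ along the map $[m]:x\mapsto x^m$. Since $m$ is prime to $p$, we have $\Sw(J_1)=m\Sw(J)\geq3\dim J$. Tensoring with $\ca{L}_b$ changes each break at infinity by at most $1$, so $\Sw(J_1\otimes\ca{L}_b)\geq2\dim J$. Thus $H^1(\A^1_k,J_1\otimes\ca{L}_b)\neq0$, and the map
\[ \alpha_b:H^1(\A^1_k,N_1\otimes\ca{L}_b)\rightarrow H^1(\A^1_k,N_1'\otimes\ca{L}_b) \]
is non-zero for every $b\in k$.

Next consider the Fourier transform
\[ \ca{F}=R^1\mathrm{pr}_{2*}\left(\mathrm{pr}_1^*N_1\otimes\ca{L}_{\psi(xy)}\right). \]
By generic base change \cite[Th.~finitude, 1.9]{Del77}, there is a dense open subset of $\A^1_{\F_q}$ on which $\ca{F}$ is lisse, with stalks $H^1(\A^1_k,N_1\otimes\ca{L}_b)$. Since $F$ is finite, Chebotarev's theorem gives a closed point of this open set whose Frobenius acts trivially on the stalk. Let $a\in k$ lie over this point, and put $e=[\F_q(a):\F_q]$ and $Q=q^e$. Let
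\[ A:\A^1_{\F_q}\rightarrow\A^1_{\F_q},\qquad x\mapsto x^Q-x, \]
and take $f=[m]\circ A$.

Over $\F_Q$, the map $A$ is the Lang torsor of the additive group, so that $A_*F=\bigoplus_{b\in\F_Q}\ca{L}_b$ as sheaves on $\A^1_{\F_Q}$. By the projection formula,
\[ H^1(\A^1_k,f^*N)=\bigoplus_{b\in\F_Q}H^1(\A^1_k,N_1\otimes\ca{L}_b), \]
and similarly for $N'$. The Frobenius $\phi$ of $\F_q$ permutes the summands according to the Galois action on the indices $b$. By the choice of $a$, the power $\phi^e$ is the identity on the summand indexed by $a$. Choose $u$ in this summand with $\alpha_a(u)\neq0$. Then
\[ u+\phi u+\cdots+\phi^{e-1}u \]
is fixed by $\phi$, and so comes from $H^1(\A^1_{\F_q},f^*N)$. The $e$ conjugates of $a$ are distinct, so the image of this class in $H^1(\A^1_k,f^*N')$ has $a$-component $\alpha_a(u)\neq0$. This proves (2).

For (1), note first that $[m]_*$ is surjective on $\pib$. Indeed, $[m]$ is totally ramified at $0$, so it pulls back connected \'etale covers to connected \'etale covers. The image of $A_*$ is normal in $\pib$, with quotient the additive group of $\F_Q$. So the image of $f_*$ is normal, with quotient an elementary abelian $p$-group. Suppose that $\eta$ is a non-trivial character of this quotient. Then $\Sw([m]^*\eta)=m\Sw(\eta)\geq3$. On the other hand, $[m]^*\eta$ is trivialised by $A$, so it is one of the $\ca{L}_b$ and has Swan conductor at most $1$. Hence there is no such $\eta$, and $f_*$ is surjective.
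\end{proof}

\begin{corollary}\label{cor: line}
If there is an elliptic homomorphism $\pi_1(\A^1_{\F_q})\rightarrow G(\Qb_\lambda)$ for one $\lambda$, then there is a geometrically dense one for every $\lambda$.
\end{corollary}

\begin{proof}
Among all elliptic homomorphisms, at all places $\lambda$, choose one $\rho$ of least defect. Suppose that $d(\rho)>0$, and let $\rhob$ be as in Proposition \ref{prop: reduce}. By Remark \ref{rem: J}, we may apply Proposition \ref{prop: fourier} to $\alpha$, obtaining a map $f$. By part (1) of that proposition, $f^*\rhob$ has the same geometric image as $\rhob$. It is therefore elliptic, with the same invariants in $V_F$. By part (2), it satisfies the hypothesis of Proposition \ref{prop: lower}. So it has a lift, necessarily elliptic, of defect less than $d(\rho)$. This is a contradiction.

Thus $d(\rho)=0$, and $\rho$ is geometrically dense by Lemma \ref{lemma: ell}. So are all of its companions.
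\end{proof}

We will apply this twice, first to $\SL_2$ and then to $G$.

\begin{lemma}\label{lemma: sl2}
For every $\lambda$ there is a geometrically dense $\sigma:\pi_1(\A^1_{\F_p})\rightarrow\SL_2(\Qb_\lambda)$.
\end{lemma}

\begin{proof}
If $p$ is odd, take the Fourier transform of $\ca{L}_{\psi(x^2)}$ tensored with the quadratic Kummer sheaf. If $p=2$, take that of $\ca{L}_{\psi(x^3)}$. Here $\psi$ now has values in $\Qb_\lambda^\times$. In either case we obtain a geometrically irreducible lisse sheaf of rank $2$ on $\A^1_{\F_p}$ \cite[Ch.~8]{Kat88}. Since $H^2(\A^1_{\F_p},\Z/2)=0$, the associated homomorphism to $\mathrm{PGL}_2$ lifts to $\SL_2$. The lift is geometrically irreducible, so $\fr{sl}_2$ is a semisimple $\pib$-module with no invariants. It is therefore elliptic, and Corollary \ref{cor: line} applies.
\end{proof}

\begin{theorem}\label{theo: main2}
Let $G$ be a pinned semisimple group, and $\F_q$ a finite field of characteristic $p$. For any $\lambda$, there is a geometrically dense homomorphism $\pi_1(\A^1_{\F_q})\rightarrow G(\Qb_\lambda)$ if and only if $\pi_0(G)$ is the Galois group of a geometrically connected \'etale cover of $\A^1_{\F_q}$. In particular, there always is one when $G$ is connected.
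\end{theorem}

\begin{proof}
The condition is clearly necessary. Conversely, such a cover and a section of $E\rightarrow H$ give a homomorphism $\tau:\pi\rightarrow E$ under which $\pib$ maps onto $H$. Lemmas \ref{lemma: sl2} and \ref{lemma: seed} then provide an elliptic homomorphism, and we conclude by Corollary \ref{cor: line}.
\end{proof}

\section{Curves over \texorpdfstring{$\overline{\F}_p$}{the algebraic closure}}\label{sec: curves}

Let us now fix a curve $X$ over $k$, and allow its model $X_0/\F_q$ to be replaced by any constant field extension. Cohomology classes are then easy to come by, provided that the relevant Euler characteristics are negative.

\begin{proposition}\label{prop: geom}
Let $\rho_0:\pi\rightarrow G(\Qb_\lambda)$ be elliptic, and suppose that $\chi(X,J)<0$ for every $\pib$-composition factor $J$ of $\g\circ\rho_0$. Then, after extending $\F_q$, there is a geometrically dense $\rho:\pi\rightarrow G(\Qb_\lambda)$ such that
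\[ \chi(X,W\circ\rho)=\chi(X,W\circ\rho_0) \]
for every representation $W$ of $G$.
\end{proposition}

\begin{proof}
Consider all elliptic $\rho$, at all places and over all extensions of $\F_q$, which satisfy the displayed equalities and for which the composition factors of $\g\circ\rho$ have negative Euler characteristic. Choose one of least defect. Suppose that $d(\rho)>0$, and take $\rhob$ as in Proposition \ref{prop: reduce} and $J\subset\g_F$ as in Remark \ref{rem: J}. Then $\chi(X,J)<0$, so $H^1(\pib,J)\neq0$. Extend $\F_q$ until Frobenius acts trivially on the finite group $H^1(\pib,\g_F)$. Any non-zero class in $H^1(\pib,J)$ then gives a class $c$ as in Proposition \ref{prop: lower}, and we get a lift $\rho'$ of $\rhob$ with $d(\rho')<d(\rho)$.

The reduction of a composition factor of $\g\circ\rho'$ is made up of composition factors of $\g_F$, so it has negative Euler characteristic. By Proposition \ref{prop: reduce}(3), $\rho'$ also satisfies the displayed equalities. This contradicts the choice of $\rho$. Hence $d(\rho)=0$, and the companion of $\rho$ at $\lambda$ has the required properties.
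\end{proof}

\begin{theorem}\label{theo: main3}
Let $X$ be a projective curve of genus at least two over $k$, and $G$ a pinned semisimple group. For any $\lambda$, some model of $X$ admits a geometrically dense homomorphism $\pi\rightarrow G(\Qb_\lambda)$ if and only if $\pi_0(G)$ is a quotient of $\pi_1(X)$.
\end{theorem}

\begin{proof}
Again only sufficiency needs proof. Every non-zero lisse sheaf on $X$ has negative Euler characteristic. So by Proposition \ref{prop: geom} it is enough to find an elliptic homomorphism.

The number of irreducible rank $2$ lisse sheaves on $X$ which descend to $\F_{q^m}$ is asymptotic to $q^{m(4g-3)}$ as $m\rightarrow\infty$, where $g$ is the genus \cite{Dri81,Yu23}. In particular, there is one. Its determinant has finite order on $\pib$. The abelianisation of $\pib$ is torsion free, so this character has a square root of finite order. After extending $\F_q$ and twisting, we therefore obtain a geometrically irreducible, and so elliptic, homomorphism to $\SL_2$. This proves the theorem for $G=\SL_2$.

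In general, a surjection $\pib\rightarrow H$ extends to $\pi$ after extending $\F_q$. We compose it with a section of $E\rightarrow H$, and apply Lemma \ref{lemma: seed}.
\end{proof}

On an affine curve we can treat all semisimple groups. With a view to the next section, we also arrange for certain cohomology groups to be big. Note that $p(G)$ contains every torus of $G$, and hence contains $G^\circ$. Since the finite group $E$ maps onto $H$, it follows that $p(G)$ is the preimage of $p(H)$.

\begin{proposition}\label{prop: affine}
Let $X$ be an affine curve over $k$, and put $n=1-\chi(X)$. Suppose that $H/p(H)$ is generated by $n$ elements. Let $C>0$ be an integer, and let $\ca{W}$ be a finite set of irreducible representations of $G$, on each of which $p(G)$ acts non-trivially. Then for any $\lambda$, some model of $X$ admits a geometrically dense $\rho:\pi\rightarrow G(\Qb_\lambda)$ with
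\[ \dim H^1(X,W\circ\rho)\geq C\quad\text{for all }W\in\ca{W}. \]
\end{proposition}

\begin{proof}
It suffices to find $\rho_0$ satisfying the hypotheses of Proposition \ref{prop: geom}, with $\chi(X,W\circ\rho_0)\leq-C$ for all $W\in\ca{W}$.

We first deal with the set $\ca{W}_0$ of those $W\in\ca{W}$ which factor through $H$. Let $\overline{W}$ be the reduction of such a $W$ over a finite splitting field for $H$, of characteristic prime to $p|H|$. Put
\[ D=\bigoplus_{W\in\ca{W}_0}\overline{W}^{\oplus C},\qquad\Gamma=D\rtimes H. \]
Each $\overline{W}$ is irreducible, and the normal subgroup $p(H)$ acts non-trivially on it. So $D=[D,p(H)]\subset p(\Gamma)$, and $\Gamma/p(\Gamma)=H/p(H)$. By the theorem of Raynaud and Harbater, there is a surjection $\pib\rightarrow\Gamma$. Its $C$ components in $\overline{W}$ are cocycles for the induced map $\pib\rightarrow H$. Their classes are linearly independent, because no non-trivial combination of them vanishes on the kernel of $\pib\rightarrow H$. Hence $\chi(X,\overline{W})\leq-C$. The Swan conductors of $W$ and $\overline{W}$ agree, as they depend only on the dimensions of the invariants of subgroups of $H$. So $\chi(X,W)\leq-C$ as well.

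Since $X$ is affine, $\pib$ has cohomological dimension at most one, and is therefore a projective profinite group. So $\pib\rightarrow H$ lifts to $\tau:\pib\rightarrow E$. By Riemann--Roch, there is a regular function $h$ on $X$ with a pole of order $\nu$ prime to $p$ at some point $y$ at infinity. We extend $\F_q$ so that $\tau$ and $h$ are defined over it. Let $\sigma$ be as in Lemma \ref{lemma: sl2}. For $m$ prime to $p$, let $\sigma_m$ be the pull-back of $\sigma$ along $h^m:X_0\rightarrow\A^1$. It is geometrically dense, since $h^m$ induces a map with open image on geometric fundamental groups. By Lemma \ref{lemma: seed}, $\rho_m=(\varphi\circ\sigma_m)\cdot\tau$ is elliptic.

For $j>0$, the sheaf $S^j\circ\sigma$ on $\A^1_k$ is non-trivial, so its largest break $\beta_j$ at infinity is positive. The largest break of $S^j\circ\sigma_m$ at $y$ is $m\nu\beta_j$. If $B$ is a fixed representation of $\tau(\pib)$, then for large $m$ this is also the largest break of $(S^j\circ\sigma_m)\otimes B$. Therefore
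\[ \chi(X,(S^j\circ\sigma_m)\otimes B)\rightarrow-\infty\quad\text{as }m\rightarrow\infty. \]
For $j=0$ this Euler characteristic does not depend on $m$. By Lemma \ref{lemma: seed}, the Euler characteristics of all composition factors of $\g\circ\rho_m$, and of all $W\circ\rho_m$ with $W\in\ca{W}\setminus\ca{W}_0$, thus tend to $-\infty$. We may take $\rho_0=\rho_m$ for $m$ large.
\end{proof}

\section{The unipotent radical}\label{sec: unip}

We now drop the assumption that $G$ is semisimple, and prove the first theorem of the introduction. The passage from the abelianised unipotent radical to the whole group is modelled on Kovacic's argument in differential Galois theory \cite{Kov69}.

\begin{theorem}\label{theo: main1}
Let $X$ be the complement of $s\geq1$ points in a projective curve of genus $g$ over $k$, and put $n=2g+s-1$. Let $\ell\neq p$ be a prime. A linear algebraic group $G$ over $\Qb_\ell$ is the monodromy group of an arithmetic lisse sheaf on $X$ if and only if:
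\begin{enumerate}
\item the radical of $G^\circ$ is unipotent;
\item $G/p(G)$ has a Zariski dense subgroup generated by $n$ elements.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a Levi decomposition $G=U\rtimes L$, with $U$ the unipotent radical. Condition (1) says that $L$ is semisimple.

Suppose that $G$ is the monodromy group of an arithmetic sheaf. Then $L$ is that of its semisimplification, so (1) holds by \cite[1.3.8]{Del80}. Since $p(G)\supset p(L)$, the group $G/p(G)$ is an extension of a finite group of order prime to $p$ by a unipotent group. Compact subgroups of unipotent groups over $\Qb_\ell$ are pro-$\ell$. Hence $\pib\rightarrow G/p(G)$ factors through the maximal prime-to-$p$ quotient of $\pib$. This is topologically generated by $n$ elements \cite[XIII, 2.12]{SGA1}, which gives (2).

Conversely, assume (1) and (2). Write
\[ U^{\mathrm{ab}}=\bigoplus_iW_i^{\oplus m_i}, \]
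where the $W_i$ are distinct irreducible representations of $L$. The finite group $L/p(L)$ is a quotient of $G/p(G)$, so it has $n$ generators. By Proposition \ref{prop: affine}, there is a homomorphism $\rho:\pib\rightarrow L(\Qb_\ell)$ with dense image, which descends to a finite field, and for which
\begin{equation}\label{eq: mult}
m_i\leq\dim H^1(\pib,W_i)
\end{equation}
whenever $p(L)$ acts non-trivially on $W_i$.

We claim that \eqref{eq: mult} also holds when $p(L)$ acts trivially on $W_i$. In this case $W_i\circ\rho$ is tame, so
\[ \dim H^1(\pib,W_i)=(n-1)\dim W_i+\dim W_i^L. \]
The quotient $W_i^{\oplus m_i}\rtimes(L/p(L))$ of $G$ has no element of order $p$, so it is a quotient of $G/p(G)$. It therefore receives a homomorphism with dense image from the free group $\Phi$ on $n$ generators. This homomorphism defines $m_i$ classes in $H^1(\Phi,W_i)$. They are linearly independent, since otherwise $\Phi$ would have finite image in some quotient $W_i\rtimes(L/p(L))$. As $\Phi$ maps onto $L/p(L)$, the dimension of $H^1(\Phi,W_i)$ is also $(n-1)\dim W_i+\dim W_i^L$. The claim follows.

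For each $i$, choose $m_i$ cocycles $\pib\rightarrow W_i$ with linearly independent classes. Together they define a lift
\[ \rho_1:\pib\rightarrow U^{\mathrm{ab}}\rtimes L \]
of $\rho$. Let $M$ be the Zariski closure of its image. Then $M$ maps onto $L$, and $M\cap U^{\mathrm{ab}}$ is an $L$-submodule. If this submodule were proper, it would be killed by a non-zero $L$-linear map $U^{\mathrm{ab}}\rightarrow W_i$, for some $i$. The image of $M$ in $W_i\rtimes L$ would be a complement to $W_i$, and so conjugate to $L$. A non-trivial linear combination of our cocycles would then be a coboundary. Hence $\rho_1$ has dense image.

Finally we lift $\rho_1$ along the lower central series of $U$. Each step is an extension by a vector group, and so admits a section as a morphism of varieties. The obstruction to lifting therefore lies in the continuous $H^2$ of $\pib$ with coefficients in an $\ell$-adic representation. This group vanishes, because $X$ is affine. We obtain a homomorphism $\pib\rightarrow G(\Qb_\ell)$, whose Zariski closure $M'$ maps onto $G/[U,U]$. Then $M'\cap U$ maps onto $U^{\mathrm{ab}}$. As $U$ is nilpotent, we get $M'\supset U$, and so $M'=G$.

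Any faithful representation of $G$ now gives a lisse sheaf with monodromy group $G$. Its semisimplification is the composite of $\rho$ with a representation of $L$, so it is arithmetic.
\end{proof}

For example, the monodromy groups of arithmetic sheaves on $\A^1_k$ are exactly the groups $G$ with $G=p(G)$ and whose radical is unipotent. The connected ones are exactly the connected perfect groups.

\section{Applications}\label{sec: app}

We end with three consequences of Theorem \ref{theo: main2}. The first is that the affine line may be replaced by almost any open variety.

\begin{corollary}
Let $Y_0$ be a normal, geometrically connected variety over a finite field of characteristic $p$, which admits a non-constant regular function. Then every connected semisimple group over $\Qb_\ell$ is both the arithmetic and the geometric monodromy group of a lisse sheaf on $Y_0$ which is pure of weight $0$.
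\end{corollary}

\begin{proof}
Compose the homomorphism of Theorem \ref{theo: main2} with a faithful representation. The resulting sheaf on $\A^1_{\F_p}$ is pure of weight $0$ by \cite[Th\'eor\`eme VII.6]{Laf02}. Now pull it back along the given function. The induced map on geometric fundamental groups has open image, and the group is connected, so the monodromy groups do not change.
\end{proof}

Next, reducing our sheaves modulo primes gives cases of Abhyankar's affine arithmetical conjecture for finite groups.

\begin{corollary}
Let $G$ be a split, simply connected, almost simple group. There is a number field $K$ with the following property. For all but finitely many primes $\ell$ which split completely in $K$, the group $G(\F_\ell)$ is the Galois group of a geometrically connected \'etale cover of $\A^1_{\F_p}$.
\end{corollary}

\begin{proof}
Take a geometrically dense homomorphism as in Theorem \ref{theo: main2}. By \cite[Proposition 6.6]{BHKT19}, there is a number field $K$ such that its companions $\rho_\lambda$ can be conjugated into $G(K_\lambda)$. Suppose that $K_\lambda=\Q_\ell$. Choose a $\pi$-stable lattice $\Lambda$ in a fixed faithful representation of $G$, and let $\ca{G}_\lambda$ be the closure of $G_{\Q_\ell}$ in $\GL(\Lambda)$. Then $\rho_\lambda$ takes values in $\ca{G}_\lambda(\Z_\ell)$.

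By \cite[Theorem 1.1]{BGP19}, for almost all $\lambda$ the group scheme $\ca{G}_\lambda$ is semisimple, and its special fibre is the Nori envelope of the image $\Gamma$ of $\pib$ in $\GL(\Lambda/\ell)$. The generic fibre is split, so the special fibre is $G_{\F_\ell}$. By \cite[Theorem B]{Nor87}, for large $\ell$ the group $\Gamma$ contains all elements of order $\ell$ in $G(\F_\ell)$. These generate $G(\F_\ell)$, as $G$ is simply connected. So $\pi$ and $\pib$ both have image $G(\F_\ell)$.
\end{proof}

Lastly, there is a $p$-adic version.

\begin{corollary}
Every connected semisimple group over $\Qb_p$ is the Tannakian monodromy group of an overconvergent $F$-isocrystal on $\A^1_{\F_p}$ with coefficients in $\Qb_p$.
\end{corollary}

\begin{proof}
Using Abe's work \cite{Abe18}, it is shown in \cite[\S7]{Dri18} that on a curve Theorem \ref{theo: comp} remains true for places $\mu$ dividing $p$, with overconvergent $F$-isocrystals in place of lisse sheaves. Apply this to the homomorphism given by Theorem \ref{theo: main2}.
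\end{proof}

\end{document}
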